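\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\bH}{\mathbb H}
\newcommand{\sT}{\mathcal T}
\newcommand{\sM}{\mathcal M}
\newcommand{\sQ}{\mathcal Q}
\newcommand{\sL}{\mathcal L}
\newcommand{\sU}{\mathcal U}
\newcommand{\MF}{\mathcal{MF}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\tilde}{\widetilde}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{defn}{Definition}
\theoremstyle{definition}
\newtheorem{question}{Question}
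\newtheorem*{rem}{Remark}

\begin{document}

\title{A sharp uniform bound on Weil-Petersson area}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a surface $B$ mapped into the moduli space of Riemann surfaces of genus $g$ has Weil-Petersson symplectic area at most $\frac{10\pi^2}{3}(g-1)|\chi(B)|$, and that this bound is optimal. It follows that every surface bundle over a surface satisfies $|\sigma|\leq\frac5{18}\chi$. We construct bundles of large fiber genus which show that $\frac5{18}$ is the best possible constant. Further consequences are the bound $\frac{17}6$ for the slope of a Kodaira fibration, which answers a question of LeBrun, and the optimal form of the canonical class inequality for semistable families of curves.
\end{abstract}

\maketitle

\section{Introduction}
Fix a closed oriented surface $S_g$ of genus $g\geq2$. We write $\sT_g$ for its Teichm\"uller space, $\Mod(S_g)$ for its mapping class group and $\sM_g$ for the moduli space, regarded as an orbifold. We normalize the Weil-Petersson form so that $\omega_{wp}=\sum d\ell_i\wedge d\tau_i$ in Fenchel-Nielsen coordinates. By Wolpert \cite{Wol83,Wol90}, it extends to the Deligne-Mumford compactification $\overline{\sM}_g$ and represents $2\pi^2\kappa$, where $\kappa$ is the first Miller-Morita-Mumford class.

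Weil-Petersson lengths are by now well controlled in terms of the genus. The square roots of the injectivity radius and of the systole are Lipschitz with constants independent of $g$ \cite{Wu20,BB}, and the diameter of $\sM_g$ has order $\sqrt g\ln g$ \cite{CP,Wu26}. This paper concerns the two-dimensional problem: how much Weil-Petersson area can a surface of given topological type carry? A \emph{multitwist} will mean a product of integer powers of Dehn twists about disjoint simple closed curves.

\begin{defn}
Let $B$ be a compact connected oriented surface with $\chi(B)<0$, possibly with boundary. A homomorphism $u:\pi_1(B)\to\Mod(S_g)$ is \emph{admissible} if it sends every boundary component to a multitwist. Realize $u$ by a map $B\to\sM_g$, and cap each boundary circle with a small disk in $\overline{\sM}_g$ in which the twisting curves are pinched. We write $\kappa(u)$ for the degree of $\kappa$ on the resulting closed surface, and set
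\[\Area_{wp}(u):=2\pi^2\kappa(u).\]
\end{defn}

\noindent If $B$ is closed, or if $u$ is the monodromy of a holomorphic semistable family, then $\Area_{wp}(u)$ is the integral of $\omega_{wp}$. Our main result is the following.

\begin{theorem}\label{mt}
Let $g\geq2$. Every admissible $u:\pi_1(B)\to\Mod(S_g)$ satisfies
\[|\Area_{wp}(u)|\leq\frac{10\pi^2}{3}(g-1)|\chi(B)|,\quad\text{that is,}\quad|\kappa(u)|\leq\frac56(2g-2)|\chi(B)|.\]
For every $g\geq 2$, equality holds for some holomorphic semistable family.
\end{theorem}

\begin{rem}
For holomorphic families, the second inequality with $1$ in place of $\frac56$ is the canonical class inequality of Vojta \cite{Voj}. Tan \cite{Tan} and Liu \cite{Liu} proved that it is strict; Liu's proof uses the Weil-Petersson curvature and the Schwarz lemma. Our proof uses no curvature estimate. We construct an integer valued invariant of triples of measured foliations, analogous to the Maslov index, and show that its absolute value is at most $5(g-1)$. Theorem \ref{mt} then follows by the classical argument of Milnor and Wood \cite{Mil,Wood}.
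\end{rem}

Write $\sigma(E)$ for the signature of a closed oriented $4$-manifold $E$. A \emph{Kodaira fibration} is a non-isotrivial holomorphic submersion of a compact complex surface $E$ onto a curve, with connected fibers. Its \emph{slope} is $c_1^2(E)/c_2(E)$.

\begin{corollary}\label{mt-2}
Let $E$ be an oriented $S_g$-bundle over a closed oriented surface of genus at least $2$. Then
\[|\sigma(E)|\leq\frac5{18}\chi(E).\]
In particular, every Kodaira fibration has slope at most $\frac{17}6$.
\end{corollary}
\begin{proof}
Let $B$ be the base and $u$ the monodromy. The signature theorem gives $\kappa(u)=3\sigma(E)$, and $\chi(E)=(2g-2)|\chi(B)|$. So the first claim is Theorem \ref{mt}. The second follows from $c_1^2=3\sigma+2\chi$ and $c_2=\chi$.
\end{proof}

\begin{rem}
\begin{enumerate}
\item Kotschick \cite{Kot98} obtained the constant $\frac12$ from Seiberg-Witten theory, and Hamenst\"adt \cite{Ham12,Ham20} improved it to $\frac13$. The latter is also what the Bogomolov-Miyaoka-Yau inequality gives for complex surfaces. The idea of computing the signature from the zeros of a family of quadratic differentials appears in Hamenst\"adt's work, which is the closest to ours.
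\item Kodaira fibrations have slope less than $3$ by \cite{Liu}. LeBrun asked whether their slopes are bounded away from $3$; see \cite{CR}. Corollary \ref{mt-2} gives a positive answer.
\end{enumerate}
\end{rem}

\begin{corollary}\label{mt-3}
Let $f:E\to C$ be a semistable family of curves of genus $g\geq2$ over a curve of genus $b$, with $n$ singular fibers and $2b-2+n>0$. Then
\[K_{E/C}^2\leq\frac56(2g-2)(2b-2+n)\quad\text{and}\quad\deg f_*K_{E/C}\leq\frac{5g}{12}(2b-2+n).\]
The first inequality is optimal for every $g$.
\end{corollary}
\begin{proof}
The monodromy $u$ is admissible and $\kappa(u)=K_{E/C}^2$, so the first inequality and its optimality are contained in Theorem \ref{mt}. For the second, use the slope inequality $K_{E/C}^2\geq\frac{4(g-1)}g\deg f_*K_{E/C}$ of \cite{Xiao,CH}.
\end{proof}

\noindent In the classical Arakelov inequality the coefficient $\frac{5g}{12}$ is replaced by $\frac g2$.

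The extremal families that we use in Theorem \ref{mt} are Teichm\"uller curves, and these always have singular fibers. For closed bases, set
\[\mu(g)=\sup_E\frac{|\sigma(E)|}{\chi(E)},\]
where $E$ runs over the bundles in Corollary \ref{mt-2}. To our knowledge the largest ratio found before is $\frac29$, attained by the Kodaira fibrations of slope $\frac83$ of Catanese and Rollenske \cite{CR}. We show that the constant in Corollary \ref{mt-2} cannot be lowered.

\begin{theorem}\label{mt-4}
We have
\[\lim_{g\to\infty}\mu(g)=\frac5{18}.\]
\end{theorem}

\begin{rem}
For $g\geq3$, let $b(g,k)$ be the least genus of the base of an $S_g$-bundle of signature $4k$. A problem of Mess \cite[Problem 2.18]{Kir} asks for $G_g=\lim_{k\to\infty}b(g,k)/k$; see \cite{EKKOS,BD} for upper bounds of order $1/g$. Passing to covers of the base shows that $(g-1)G_g=1/\mu(g)$. Our results therefore give
\[G_g\geq\frac{18}{5(g-1)}\quad\text{and}\quad\lim_{g\to\infty}g\,G_g=\frac{18}5.\]
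\end{rem}

The bundles constructed for Theorem \ref{mt-4} need not be holomorphic, so we leave the following question open.

\begin{question}
Is $\frac{17}6$ the supremum of the slopes of Kodaira fibrations?
\end{question}

\noindent\textbf{Plan of the paper.} In Section \ref{sec-prel} we collect the facts that we need on quadratic differentials and the class $\kappa$. Section \ref{sec-paths} studies paths of differentials with a fixed horizontal foliation. The bound for triples of foliations, which is the main step, is proved in Section \ref{sec-ine}. We deduce Theorem \ref{mt} in Section \ref{sec-mt} and Theorem \ref{mt-4} in Section \ref{sec-large}.

\section{Preliminaries}\label{sec-prel}

\subsection{Quadratic differentials and measured foliations}\label{ss-mf}
Let $\sQ_g$ be the space of nonzero holomorphic quadratic differentials $q$ on surfaces $X\in\sT_g$. Let $\MF$ be the space of nonzero measured foliations on $S_g$, up to isotopy and Whitehead moves. We write $h(q)\in\MF$ for the class of the horizontal foliation of $q$, with transverse measure $|\im\sqrt q|$. A pair $F,G\in\MF$ \emph{fills} if $i(F,H)+i(G,H)>0$ for all $H\in\MF$.

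\begin{theorem}[Hubbard-Masur \cite{HM}, Gardiner-Masur \cite{GM}]\label{HM}
\mbox{}
\begin{enumerate}
\item The map $q\mapsto(X,h(q))$ is a homeomorphism $\sQ_g\to\sT_g\times\MF$.
\item The map $q\mapsto(h(q),h(-q))$ is a homeomorphism from $\sQ_g$ onto the open set of filling pairs.
\end{enumerate}
\end{theorem}

\noindent We denote the inverse of the first map by $(X,F)\mapsto q_F(X)$. For a filling pair, $X_{F,G}=X_{G,F}$ denotes the surface given by the second part, so that
\begin{equation}\label{opp}
q_G(X_{F,G})=-q_F(X_{F,G}).
\end{equation}

Let $\MF^*$ be the set of classes of foliations with only three-pronged singularities and no saddle connections. No Whitehead move applies to such a foliation. Hence, for $F\in\MF^*$, the differential $q_F(X)$ has simple zeros for every $X$. Let $\sU\subset\MF^*$ be the subset of uniquely ergodic classes. It is $\Mod(S_g)$-invariant, and it is dense in $\MF$ by \cite{Mas,Vee}. An element $F\in\sU$ has zero intersection number only with its own multiples, so it fills with every $G\notin\R_{>0}F$.

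For points $x,y$ of the universal cover of $X$, let $d_q(x,y)$ be the infimum of $\int|\im\sqrt q|$ over all paths from $x$ to $y$. The infimum is attained on the flat geodesic and is continuous in $(q,x,y)$; see \cite{Str} for background. The associated metric space is the tree dual to $F=h(q)$. Its isometry type depends only on $F$, and its branch points are the images of the zeros. Thus
\[\Lambda(F):=\{d_q(x,y);\ x,y\text{ are zeros of the lift of }q\}\]
is a countable set depending only on $F$. The \emph{holonomy} of a saddle connection is the number $Z=\int\sqrt q$, defined up to sign. It satisfies $|\im Z|\in\Lambda(F)$.

Suppose that $q$ has simple zeros, and let $\widehat X\to X$ be the double cover on which $\sqrt q$ is defined. The periods of $\sqrt q$ on the anti-invariant homology $H_1^-(\widehat X;\Z)$ are local coordinates on $\sQ_g$. A saddle connection $\gamma$ lifts to a cycle $\widehat\gamma\in H_1^-(\widehat X;\Z)$ whose period is twice the holonomy. We call $q$ \emph{generic} if it has simple zeros and any two linearly independent classes in $H_1^-(\widehat X;\Z)$ have $\R$-linearly independent periods. This property is preserved when $q$ is multiplied by $e^{it}$. By Baire's theorem in period coordinates, the generic $q$ with $h(q),h(-q)\in\MF^*$ are dense in $\sQ_g$.

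\subsection{The discriminant}
For a family of stable curves of genus $g$, let $K$ be the relative dualizing sheaf. The Deligne pairing $\langle K,K\rangle$ is a line bundle on the base with first Chern class $\kappa$; see \cite{Del}. Put
\[\sL=\langle K^2,K^3\rangle=\langle K,K\rangle^{\otimes6}\quad\text{and}\quad N=10(g-1).\]
Let $q$ be a section of $K^2$ which has isolated zeros on each fiber and does not vanish at the nodes, and let $W$ be its divisor. The fiberwise derivative of $q$ is a section of $K^3|_W$. Its norm is a section of the line bundle $\mathrm{Nm}_W(K^3)$ on the base, which $q$ identifies with $\sL$. We call the resulting section $\Delta(q)$ of $\sL$ the \emph{discriminant}; compare \cite{KZ}. In particular we obtain a holomorphic $\Mod(S_g)$-equivariant map $\Delta:\sQ_g\to\sL$ over $\sT_g$.

\begin{lemma}\label{disc}
\mbox{}
\begin{enumerate}
\item $\Delta(q)\neq0$ if and only if all zeros of $q$ are simple.
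\item $\Delta(aq)=a^N\Delta(q)$ for $a\in\C^*$. In particular $\Delta(-q)=\Delta(q)$.
\item Suppose that $q_0\in\sQ_g$ has only simple and double zeros. Let $D_1,\dots,D_k$ be disjoint disks whose union contains all double zeros. Suppose that each disk contains either a double zero, or two simple zeros and a saddle connection joining them, and contains no other zero. For $q$ near $q_0$ put
\[Z_j(q)=\frac12\oint_{\partial D_j}\sqrt q,\]
for a continuous choice of the square root. Then $Z_j(q)=0$ if $q$ has a double zero in $D_j$, and otherwise $Z_j(q)$ is the holonomy of a saddle connection in $D_j$. Near $q_0$, the discriminant is $Z_1\cdots Z_k$ times a nowhere vanishing continuous section of $\sL$.
\end{enumerate}
\end{lemma}
\begin{proof}
In local coordinates, $\Delta(q)$ is a unit times the product of the derivatives of $q$ at its zeros. This gives (1). Scaling $q$ by $a$ multiplies the norm by $a^{4g-4}$ and the identification with $\sL$ by $a^{6g-6}$. This gives (2).

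For (3), a saddle connection between simple zeros survives small perturbations, and $Z_j$ is its nonzero holonomy. Near a double zero, write $q=v(z)(z^2-\epsilon)\,dz^2$ with $v$ a unit. The two zeros $\pm\sqrt\epsilon$ contribute a unit times $\epsilon$ to $\Delta(q)$. If $\epsilon\neq0$, the flat geodesic between them is short, so it is a saddle connection in $D_j$. Finally,
\[Z_j(q)=\pm\epsilon\int_{-1}^1\sqrt{v(\sqrt\epsilon\,x)}\,\sqrt{x^2-1}\,dx\]
is also a unit times $\epsilon$.
\end{proof}

\subsection{The number $\kappa(u)$}\label{ss-kappa}
Let $P\to\sT_g$ be the circle bundle of $\sL$, with circle $\R/\Z$. Its universal cover $\tilde P$ is a principal $\R$-bundle over the contractible space $\sT_g$. The mapping classes together with their lifts to $\tilde P$ form a central extension $\tilde\Gamma$ of $\Mod(S_g)$ by $\Z$. We write $z$ for the translation by $1$.

A multitwist $T$ has a \emph{canonical lift} $\tilde T\in\tilde\Gamma$. Take a marked stable curve in which the curves of $T$, and possibly others, are pinched. A frame of $\sL$ on its deformation space gives a $T$-invariant section of $P$ over an open subset of $\sT_g$. We let $\tilde T$ be the lift which preserves the lifts of this section to $\tilde P$. It does not depend on the frame, and it does not depend on the stable curve because the set of possible choices is connected.

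By definition, $6\kappa(u)$ is the Euler number of the pullback of $\sL$ to $B$, relative to these frames on $\partial B$. So $\kappa(u)$ is multiplicative under finite covers of $B$ and additive under gluing along boundary circles. Suppose that $B$ has genus $b$ and $n$ boundary components, and that $u$ sends standard generators to $A_i,B_i,T_j$. The usual formula for the Euler number (see \cite{Mil,Wood}) reads
\begin{equation}\label{euler}
\prod_{i=1}^b[\tilde A_i,\tilde B_i]\prod_{j=1}^n\tilde T_j=z^{\pm6\kappa(u)}.
\end{equation}
Here $\tilde A_i,\tilde B_i$ are arbitrary lifts and $\tilde T_j$ are the canonical ones. The sign will not matter.

We will use the following model. Fix a pants decomposition $\gamma_1,\dots,\gamma_{3g-3}$ and a point $w\in\bH^{3g-3}$. Replace each pair of pants by a planar theta graph with edges of length $\frac12$. Replace $\gamma_j$ by a flat horizontal cylinder of circumference $1$, height $\im w_j$ and twist $\re w_j$. This defines $q_w\in\sQ_g$ with simple zeros and with $h(q_w)=\sum(\im w_j)\gamma_j$. The Dehn twist about $\gamma_j$ acts by translating $w_j$ by $1$. In the coordinates $e^{2\pi iw_j}$, the family extends over the unit polydisk as a plumbing family of stable curves. On each neck $\{xy=e^{2\pi iw_j}\}$ the differential is a nonzero constant times $(dx/x)^2$. Therefore
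\begin{equation}\label{frame}
\Delta(q_w)\text{ is a frame of }\sL\text{ over the whole polydisk.}
\end{equation}

\subsection{Square-tiled surfaces}
The next lemma is standard; see \cite{CM,EKZ}. For an admissible $u$, let $\delta(u)$ be the total number of Dehn twists in the boundary monodromies, that is, the sum of the absolute values of all exponents.

\begin{lemma}\label{teich}
Let $q\in\sQ_g$ be tiled by $A$ unit squares, with zeros of orders $d_1,\dots,d_r\geq1$ at vertices of the tiling. There is a holomorphic semistable family whose monodromy $u:\pi_1(B)\to\Mod(S_g)$ has the following properties.
\begin{enumerate}
\item $\displaystyle\kappa(u)=\frac{|\chi(B)|}4\sum_{i=1}^r\frac{d_i(d_i+4)}{d_i+2}$.
\item Every boundary monodromy is a multitwist about core curves of cylinders of $q$.
\item If the holonomy of the core of every cylinder is at least $k$ times a primitive integer vector, then $\delta(u)\leq6A|\chi(B)|/k^2$.
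\end{enumerate}
\end{lemma}
\begin{proof}
The $SL_2(\Z)$-orbit of the tiled surface is finite. So there is a group of affine mapping classes which fixes each zero, acts trivially on $H_1(S_g;\Z/3)$, and maps isomorphically onto a torsion-free subgroup $\Gamma$ of finite index in $PSL_2(\Z)$. The family over the Teichm\"uller curve $\bH/\Gamma$ extends to a semistable family $f:E\to C$. Let $B$ be the compact core of $\bH/\Gamma$.

The zeros form disjoint sections $\Sigma_i$, and
\[2K_{E/C}=\sum d_i\Sigma_i+f^*L,\qquad\deg L=|\chi(B)|;\]
see \cite{CM}. Intersecting with $\Sigma_i$ and using adjunction gives $K_{E/C}\cdot\Sigma_i=|\chi(B)|/(d_i+2)$. Intersecting with $K_{E/C}$ then gives (1).

Consider a cusp of width $m$, and use $SL_2(\Z)$ to make its direction horizontal. The surface decomposes into cylinders with circumferences $c_i$ and heights $h_i$, where $\sum c_ih_i=A$. The monodromy twists $mh_i/c_i$ times about the $i$-th core. This gives (2). If all $c_i\geq k$, then $\sum h_i/c_i\leq A/k^2$. The widths of the cusps add up to the index of $\Gamma$, which is $6|\chi(B)|$. This gives (3).
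\end{proof}

\section{Two results on paths with a fixed foliation}\label{sec-paths}
Along a path in $\sQ_g$ we identify the underlying surfaces, and their universal covers, continuously.

\begin{lemma}\label{const}
Let $q_s$ be a path in $\sQ_g$ with $h(q_s)=F$ for all $s$.
\begin{enumerate}
\item If $x(s),y(s)$ are continuous paths of zeros in the universal cover, then $d_{q_s}(x(s),y(s))$ is constant.
\item If $Z(s)$ is continuous and is, for each $s$, either zero or the holonomy of a saddle connection of $q_s$, then $\im Z(s)$ is constant.
\item If every $q_s$ has simple zeros, then each horizontal saddle connection of one $q_s$ continues to a horizontal saddle connection along the whole path.
\end{enumerate}
\end{lemma}
\begin{proof}
The functions in (1) and (2) are continuous and take values in the countable set $\Lambda(F)\cup-\Lambda(F)$. Hence they are constant.

For (3), lift the saddle connection and follow its endpoints $x(s),y(s)$. By (1) we have $d_{q_s}(x(s),y(s))=0$ for all $s$. So the flat geodesic from $x(s)$ to $y(s)$ is a chain of horizontal saddle connections. Each link survives a small change of $s$, and stays horizontal by (2). The number of links is thus locally constant, and so it is always one.
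\end{proof}

We now describe how the zeros of a generic differential can collide along such a path.

\begin{proposition}\label{wall}
Let $q_0$ be generic and $F=h(q_0)$. Suppose that $q_F(Y)$ has a multiple zero for some $Y\in\sT_g$. Then $F$ is represented by a foliation which has only three- and four-pronged singularities and has no saddle connections.
\end{proposition}
\begin{proof}
By Theorem \ref{HM} we may join $q_0$ to $q_F(Y)$ by a path $q_s$ with $h(q_s)=F$. Stop at the first time at which a multiple zero appears, and call this time $1$. We show that the horizontal foliation of $q_1$ has the required form. The zeros of $q_s$ move continuously for $s<1$ and converge as $s\to1$.

By Lemma \ref{const}(3), the finitely many horizontal saddle connections $\gamma$ of $q_s$, for $s<1$, are the continuations of those of $q_0$. Since $q_0$ is generic, their classes $\widehat\gamma$ are pairwise proportional. The ratios of their lengths are therefore independent of $s$.

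Let $x(s),y(s)$ be zeros in the universal cover with $d_{q_1}(x(1),y(1))=0$. By Lemma \ref{const}, for $s<1$ they are joined by a fixed chain of horizontal saddle connections. Apply this first to two zeros which collide at time $1$. The length of their chain tends to zero. Since the ratios are constant, the length of \emph{every} horizontal saddle connection tends to zero. It follows that $d_{q_1}(x(1),y(1))=0$ forces $x(1)=y(1)$. Thus $q_1$ has no horizontal saddle connection.

It remains to exclude a zero of order at least $3$. For $s$ close to $1$, the horizontal saddle connections lie in small disjoint disks. They form a forest, because a closed horizontal polygon is never null-homotopic. If three zeros collided, they would lie in one tree of this forest. We would then find two horizontal saddle connections $\gamma,\gamma'$ with exactly one common endpoint. Their lifts $\widehat\gamma,\widehat\gamma'$ are simple closed curves in $\widehat X$ which cross exactly once. This is impossible for proportional homology classes.
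\end{proof}

Suppose that $F$ is as in the conclusion of Proposition \ref{wall}, with $k$ four-pronged singularities. The only foliations equivalent to this representative are obtained by splitting some of these singularities in two. Hence every $q$ with $h(q)=F$ has exactly $k$ disjoint \emph{bridges}, each of which is either a double zero or a horizontal saddle connection joining two distinct simple zeros. It has no other multiple zeros and no other horizontal saddle connections.

\section{An inequality for triples of foliations}\label{sec-ine}
For $F\in\MF^*$, Lemma \ref{disc} shows that
\[\phi_F(X):=\Delta(q_F(X))\]
is a nowhere vanishing continuous section of $\sL$ over $\sT_g$. Suppose that $F,G\in\MF^*$ fill. By \eqref{opp}, the function $\phi_G/\phi_F:\sT_g\to\C^*$ equals $1$ at $X_{F,G}$. Let
\[\alpha_{F,G}:\sT_g\to\R\]
be the continuous branch of $\frac1{2\pi}\arg(\phi_G/\phi_F)$ which vanishes at $X_{F,G}$. Then $\alpha_{G,F}=-\alpha_{F,G}$. For a pairwise filling triple in $\MF^*$ we set
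\[c(F,G,H):=\alpha_{F,G}+\alpha_{G,H}+\alpha_{H,F}.\]
This is a continuous integer valued function on $\sT_g$, so it is an integer. It is alternating in $F,G,H$. By Theorem \ref{HM} it depends continuously on the triple, so it is locally constant.

\begin{theorem}\label{triple}
Every pairwise filling triple in $\MF^*$ satisfies
\[|c(F,G,H)|\leq\frac N2=5(g-1).\]
\end{theorem}

The proof rests on the following positivity statement. Winding numbers are computed in any trivialization of $\sL$ over $\sT_g$.

\begin{proposition}\label{key}
Let $q$ be a generic differential on $X$, and put $F_t=h(e^{it}q)$. Let $Y:[0,\pi]\times[0,1]\to\sT_g$ be continuous with $Y(t,0)=X$ for all $t$, and put
\[\Phi(t,s)=q_{F_t}(Y(t,s)).\]
If $\Delta\circ\Phi$ has no zero on the boundary of the rectangle, then its winding number along the counterclockwise boundary is nonnegative.
\end{proposition}
\begin{proof}
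Let $J$ be the set of $t$ such that $\Delta\circ\Phi$ has a zero on $\{t\}\times[0,1]$. This is a compact subset of $(0,\pi)$. It suffices to show that each $t_0\in J$ is isolated in $J$, and that the winding number around
\[R=[t_0-\eta,t_0+\eta]\times[0,1]\]
is nonnegative for small $\eta>0$.

The differential $\Phi(t_0,0)=e^{it_0}q$ is generic, so Proposition \ref{wall} applies to $F_{t_0}$. Thus all differentials $\Phi(t_0,s)$ have the same number $k$ of bridges. For a given $s$, surround the bridges by disjoint disks and consider the functions $Z_1,\dots,Z_k$ of Lemma \ref{disc}(3). They are real at $\Phi(t_0,s)$. By Lemma \ref{const}(2) they remain real at $\Phi(t_0,s')$ for $s'$ near $s$. So the same disks contain the $k$ bridges of $\Phi(t_0,s')$. We can therefore follow each bridge, together with a branch of the square root around it, from $s=0$ to $s=1$.

For small $\eta$ the local functions then patch together to continuous functions $Z_j(t,s)$ on $R$, with the following two properties.
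\begin{enumerate}
\item[(a)] $\Delta\circ\Phi$ is $Z_1\cdots Z_k$ times a nowhere vanishing continuous section on $R$.
\item[(b)] $Z_j(t,s)$ is zero or the holonomy of a saddle connection of $\Phi(t,s)$.
\end{enumerate}
Choose the signs so that $Z_j(t_0,0)>0$. Since $\Phi(t,0)=e^{it}q$, we have $Z_j(t,0)=e^{i(t-t_0)/2}Z_j(t_0,0)$. For fixed $t$ the horizontal foliation of $\Phi(t,s)$ does not depend on $s$. So (b) and Lemma \ref{const}(2) give
\begin{equation}\label{imz}
\im Z_j(t,s)=Z_j(t_0,0)\sin\frac{t-t_0}2\quad\text{on }R.
\end{equation}
By (a) and \eqref{imz}, all zeros of $\Delta\circ\Phi$ in $R$ have $t=t_0$. Hence $t_0$ is isolated in $J$.

By \eqref{imz} again, the loop $Z_j(\partial R)$ meets the real axis exactly twice. At $(t_0,0)$ it crosses the positive axis upwards. At $(t_0,1)$ it crosses the real axis downwards. Its winding number is $0$ if $Z_j(t_0,1)>0$, and is $1$ if $Z_j(t_0,1)<0$. Summing over $j$ and using (a) proves the proposition.
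\end{proof}

\begin{proof}[Proof of Theorem \ref{triple}]
Since $c$ is alternating, it is enough to show that $c(F,G,H)\geq-N/2$. Since $c$ is locally constant, we may perturb the triple. By Theorem \ref{HM} and Subsection \ref{ss-mf}, we may first assume that $G=h(q)$ and $H=h(-q)$ for a generic differential $q$ on $X=X_{G,H}$. The set $h(\C^*q)$ is closed and nowhere dense in $\MF$, by Theorem \ref{HM}(1). So we may also assume that $F$ lies in $\sU$ and outside this set. Then $F$ fills with every $F_t=h(e^{it}q)$. Note that $F_0=G$ and $F_\pi=H$.

The path $t\mapsto X_{F_t,F}$ is continuous and $\sT_g$ is contractible. So there is a continuous map $Y$ on $[0,\pi]\times[0,1]$ with
\[Y(t,0)=X\quad\text{and}\quad Y(t,1)=X_{F_t,F}.\]
Define $\Phi$ as in Proposition \ref{key}, and trivialize $\sL$ by $\phi_F$. The function $\Delta(\Phi)/\phi_F(Y)$ has no zero on the boundary of the rectangle. We list the change of its argument, divided by $2\pi$, on the four sides.
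\begin{itemize}
\item On the bottom it is a constant times $e^{iNt}$, by Lemma \ref{disc}(2). The change is $N/2$.
\item On the right it is $\phi_H/\phi_F$ along a path from $X$ to $X_{H,F}$. The change is $\alpha_{H,F}(X)$.
\item On the top it is identically $1$, by \eqref{opp}. The change is $0$.
\item On the left it is $\phi_G/\phi_F$ along a path from $X_{F,G}$ to $X$. The change is $\alpha_{F,G}(X)$.
\end{itemize}
Since $\alpha_{G,H}(X)=0$, the winding number equals $N/2+c(F,G,H)$. It is nonnegative by Proposition \ref{key}.
\end{proof}

\begin{rem}
The proof identifies $N/2+c(F,G,H)$ with the number of bridges whose holonomy changes sign between the bottom and the top of the rectangle. This count was suggested by the count of tropical signs in the dilogarithm identities of cluster algebras \cite{Nak}, which we do not use.
\end{rem}

\section{Proof of Theorem \ref{mt}}\label{sec-mt}
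Two elements of $\sU$ either fill or are proportional. If $G=aF$ with $a>0$, then $\phi_G/\phi_F$ is a positive constant, and we set $\alpha_{F,G}=0$. For a filling pair, $\alpha_{F,aG}-\alpha_{F,G}$ is an integer depending continuously on $a$, so it vanishes. Hence $c$ is defined on all of $\sU^3$, and it is zero when two entries are proportional. The bound $|c|\leq N/2$ thus holds on all of $\sU^3$.

Fix $F\in\sU$. The section $\phi_F$ defines a section of $P$, which we lift to a section $\tilde\phi_F$ of $\tilde P$. Let $\tilde f\in\tilde\Gamma$ lie over $f$. Then $\tilde f\tilde\phi_F$ is a lift of $\phi_{fF}$, so there is an integer $\rho_F(\tilde f)$ with
\[\tilde f\tilde\phi_F-\tilde\phi_F=\alpha_{F,fF}+\rho_F(\tilde f).\]
It does not depend on the choice of $\tilde\phi_F$.

\begin{lemma}\label{qm}
For all $F,G\in\sU$ and $\tilde f,\tilde f'\in\tilde\Gamma$ we have
\begin{enumerate}
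\item $\rho_F(z^k)=k$ and $\rho_F(\tilde f^{-1})=-\rho_F(\tilde f)$;
\item $|\rho_F(\tilde f\tilde f')-\rho_F(\tilde f)-\rho_F(\tilde f')|\leq N/2$;
\item $|\rho_G(\tilde f)-\rho_F(\tilde f)|\leq N$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first identity is clear. The functions $\alpha$ are equivariant, so
\[\tilde f\tilde f'\tilde\phi_F-\tilde\phi_F=\alpha_{fF,ff'F}+\rho_F(\tilde f')+\alpha_{F,fF}+\rho_F(\tilde f).\]
It follows that
\[\rho_F(\tilde f\tilde f')-\rho_F(\tilde f)-\rho_F(\tilde f')=c(F,fF,ff'F).\]
This gives (2) and the rest of (1). Taking $\tilde\phi_G=\tilde\phi_F+\alpha_{F,G}$, we find in the same way that
\[\rho_G(\tilde f)-\rho_F(\tilde f)=c(G,F,fF)+c(G,fF,fG).\]
This gives (3).
\end{proof}

\begin{lemma}\label{twist}
For every $F\in\sU$ and every multitwist $T$, the canonical lift satisfies $|\rho_F(\tilde T)|\leq3N/2$.
\end{lemma}
\begin{proof}
Complete the curves of $T$ to a pants decomposition, and use the differentials $q_w$ of Subsection \ref{ss-kappa}. The multitwist acts by a translation $w\mapsto w+m$ with $m\in\Z^{3g-3}$. Fix $w$, let $X_s$ be the surface underlying $q_{w+sm}$ for $s\in[0,1]$, and put $H=h(q_w)$ and $G=h(-q_w)$. Then
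\[q_{w+sm}=q_H(X_s),\qquad X_0=X_{H,G},\qquad X_1=TX_0=X_{H,TG}.\]
Let $\psi(s)\in\tilde P$ be a continuous lift of $\Delta(q_{w+sm})$. By \eqref{frame} and the definition of the canonical lift, $\tilde T\psi(0)=\psi(1)$.

Choose $H',G'\in\sU$ very close to $H,G$. Then $X_{H',G'}$ is close to $X_0$, and $X_{H',TG'}$ is close to $X_1$. We can choose the lift $\tilde\phi_{H'}$ so that $\tilde\phi_{H'}(X_s)$ is close to $\psi(s)$ for all $s$. Since $q_G(X_0)=-q_w$, we can choose $\tilde\phi_{G'}$ to be close to $\psi(0)$ near $X_0$. Then $\tilde T\tilde\phi_{G'}$ is close to $\psi(1)$ near $X_1$. Two branches of the same argument differ by an integer, so
\[\tilde\phi_{G'}-\tilde\phi_{H'}=\alpha_{H',G'}\quad\text{and}\quad\tilde T\tilde\phi_{G'}-\tilde\phi_{H'}=\alpha_{H',TG'}.\]
Subtracting gives $\rho_{G'}(\tilde T)=c(G',H',TG')$, which has absolute value at most $N/2$. Now apply Lemma \ref{qm}(3).
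\end{proof}

\begin{proof}[Proof of Theorem \ref{mt}]
Let $B$ have genus $b$ and $n$ boundary components. Apply $\rho_F$ to \eqref{euler}. The left side is a word with $4b+n$ letters. By Lemma \ref{qm}(1), the values of $\rho_F$ on the letters of each commutator cancel. Lemmas \ref{qm}(2) and \ref{twist} therefore give
\begin{equation}\label{crude}
6|\kappa(u)|\leq(4b+n)\frac N2+\frac{3N}2n=N\bigl(|\chi(B)|+n+2\bigr).
\end{equation}
The group $\pi_1(B)$ is infinite and residually finite. So for every $k$ there is a connected cover of $B$ of some degree $d\geq k$ in which each boundary component has degree at least $k$. This cover has at most $dn/k$ boundary components. Applying \eqref{crude} to it and dividing by $d$, we get
\[6|\kappa(u)|\leq N\Bigl(|\chi(B)|+\frac{n+2}k\Bigr).\]
Letting $k\to\infty$ yields $|\kappa(u)|\leq\frac53(g-1)|\chi(B)|$, as required.

For the case of equality, take $q_w$ with all heights equal to $\frac12$ and with the vertices of the theta graphs aligned. After lengths are doubled, it is tiled by $6g-6$ unit squares, and it has $4g-4$ simple zeros. Lemma \ref{teich} gives a holomorphic semistable family with
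\[\kappa(u)=\frac{|\chi(B)|}4\cdot\frac53(4g-4)=\frac56(2g-2)|\chi(B)|.\qedhere\]
\end{proof}

\section{Surface bundles of large fiber genus}\label{sec-large}
To prove Theorem \ref{mt-4} we take Teichm\"uller curves whose boundary monodromy involves few Dehn twists, and cap them off with smooth bundles. Removing singular fibers by means of commutator relations is a technique from \cite{EKKOS}.

Throughout this section $g\geq3$, so that $\Mod(S_g)$ is perfect. We write $\cl$ for commutator length. Bounds of the following type are due to Kotschick \cite{Kot04}; we include the short argument.

\begin{lemma}\label{scl}
Let $T$ be a product of $m$ Dehn twists, or their inverses, about nonseparating curves any two of which are disjoint or equal. Then
\[\lim_{e\to\infty}\frac{\cl(T^e)}e\leq\frac m{4g+2}.\]
\end{lemma}
\begin{proof}
Let $\varphi$ be a homogeneous quasimorphism on $\Mod(S_g)$ with defect $D$. It is invariant under conjugation, additive on commuting elements, and zero on torsion. In particular it takes a single value $a$ on all nonseparating Dehn twists.

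Let $t_1,\dots,t_{2g+1}$ be the twists about a maximal chain of curves. The product $(t_1t_3\cdots t_{2g+1})(t_2t_4\cdots t_{2g})$ is conjugate to $t_1t_2\cdots t_{2g+1}$, which has finite order. The twists inside each bracket commute, so $(2g+1)|a|\leq D$. Hence $|\varphi(T)|\leq mD/(2g+1)$. By Bavard's duality theorem \cite{Bav}, the limit in the statement is the supremum of $|\varphi(T)|/2D$ over all $\varphi$ with $D>0$.
\end{proof}

\begin{proposition}\label{cap}
Let $u:\pi_1(B)\to\Mod(S_g)$ be admissible with $\kappa(u)\geq0$, and suppose that all twisting curves on $\partial B$ are nonseparating. Define $\theta$ and $\eta$ by
\[\kappa(u)=\theta\cdot\frac53(g-1)|\chi(B)|\quad\text{and}\quad\delta(u)=\eta\,(2g+1)|\chi(B)|.\]
Then
\[\mu(g)\geq\frac5{18}\cdot\frac{\theta-\eta}{1+\eta}.\]
\end{proposition}
\begin{proof}
Take a connected cover $B'\to B$ of degree $d$ in which every boundary component has degree at least $k$. Each boundary monodromy of $B'$ is conjugate to $T^e$, where $T$ is a boundary monodromy of $B$ and $e\geq k$. Cap this boundary component with a one-holed surface of genus $\max\{1,\cl(T^e)\}$, over which the homomorphism extends. This produces an $S_g$-bundle $E$ over a closed surface.

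Write the total Euler characteristic of the caps as $-\eta'd|\chi(B)|$. By Lemma \ref{scl}, we have $\eta'\leq\eta+o(1)$ as $k\to\infty$. The homomorphism on each cap is admissible. So by Theorem \ref{mt}, the caps contribute at most $\frac53(g-1)\eta'd|\chi(B)|$ to $\kappa$ in absolute value. By additivity,
\[3\sigma(E)\geq\frac53(g-1)\,d\,|\chi(B)|\,(\theta-\eta'),\]
while
\[\chi(E)=(2g-2)\,d\,|\chi(B)|\,(1+\eta').\]
Divide, and let $k\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mt-4}]
Corollary \ref{mt-2} gives $\mu(g)\leq\frac5{18}$, so only the lower bound remains. Let $X_0$ be the surface of genus $2$ from the end of Section \ref{sec-mt}. It is tiled by $6$ squares and has four simple zeros. Fix $k\geq2$. Let $X_0'$ be the mod $2$ homology cover of $X_0$, and let $X_1$ be the mod $k$ homology cover of $X_0'$. Let $g_1$ be the genus of $X_1$.

Every lift to $X_0'$ of an essential simple closed curve of $X_0$ is nonseparating. This is clear for a nonseparating curve. A separating curve already has nonseparating lifts in a double cover which is nontrivial on both of its sides, and $X_0'$ covers that double cover. A nonseparating simple closed curve of $X_0'$ is primitive in homology, so its lifts to $X_1$ have degree $k$.

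For large $g$, write
\[g-1=2d(g_1-1)+j,\qquad d\geq1,\quad0\leq j<2(g_1-1).\]
Let $X_2\to X_1$ be a connected unramified cover of degree $d$. Let $X\to X_2$ be a connected double cover branched at exactly $2j$ of the $4d(g_1-1)$ zeros. Then $X$ has genus $g$. The pulled back differential is tiled by
\[A=12d(g_1-1)\leq6(g-1)\]
squares, and it has $4g-4-8j$ simple zeros.

A regular closed geodesic of $X$ which avoids the vertices covers a simple closed geodesic of $X_0$. By the properties of $X_0'$ and $X_1$, it does so with degree at least $k$, and its image in the homology of $X_0'$ is nonzero. Thus the core of every cylinder of $X$ is nonseparating, and its holonomy is at least $k$ times a primitive integer vector.

Lemma \ref{teich} now provides an admissible $u$ to which Proposition \ref{cap} applies, with
\[\theta\geq1-\frac{2j}{g-1}\quad\text{and}\quad\eta\leq\frac{6A}{(2g+1)k^2}\leq\frac{18}{k^2}.\]
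For fixed $k$, the number $j$ stays bounded as $g\to\infty$. Hence
\[\liminf_{g\to\infty}\mu(g)\geq\frac5{18}\cdot\frac{k^2-18}{k^2+18}.\]
Letting $k\to\infty$ completes the proof.
\end{proof}

\begin{thebibliography}{EKKOS02}

\bibitem[Bav91]{Bav} C.~Bavard, \emph{Longueur stable des commutateurs}, Enseign. Math. \textbf{37} (1991), 109--150.

\bibitem[BB22]{BB} M.~Bridgeman and K.~Bromberg, \emph{Strata separation for the Weil-Petersson completion and gradient estimates for length functions}, J. Topol. Anal. (2022), doi:10.1142/S1793525321500667.

\bibitem[BD02]{BD} J.~Bryan and R.~Donagi, \emph{Surface bundles over surfaces of small genus}, Geom. Topol. \textbf{6} (2002), 59--67.

\bibitem[CH88]{CH} M.~Cornalba and J.~Harris, \emph{Divisor classes associated to families of stable varieties, with applications to the moduli space of curves}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{21} (1988), 455--475.

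\bibitem[CM14]{CM} D.~Chen and M.~M\"oller, \emph{Quadratic differentials in low genus: exceptional and non-varying strata}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{47} (2014), 309--369.

\bibitem[CP12]{CP} W.~Cavendish and H.~Parlier, \emph{Growth of the Weil-Petersson diameter of moduli space}, Duke Math. J. \textbf{161} (2012), 139--171.

\bibitem[CR09]{CR} F.~Catanese and S.~Rollenske, \emph{Double Kodaira fibrations}, J. Reine Angew. Math. \textbf{628} (2009), 205--233.

\bibitem[Del87]{Del} P.~Deligne, \emph{Le d\'eterminant de la cohomologie}, Contemp. Math. \textbf{67} (1987), 93--177.

\bibitem[EKKOS02]{EKKOS} H.~Endo, M.~Korkmaz, D.~Kotschick, B.~Ozbagci and A.~Stipsicz, \emph{Commutators, Lefschetz fibrations and the signatures of surface bundles}, Topology \textbf{41} (2002), 961--977.

\bibitem[EKZ14]{EKZ} A.~Eskin, M.~Kontsevich and A.~Zorich, \emph{Sum of Lyapunov exponents of the Hodge bundle with respect to the Teichm\"uller geodesic flow}, Publ. Math. IH\'ES \textbf{120} (2014), 207--333.

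\bibitem[GM91]{GM} F.~Gardiner and H.~Masur, \emph{Extremal length geometry of Teichm\"uller space}, Complex Variables Theory Appl. \textbf{16} (1991), 209--237.

\bibitem[Ham12]{Ham12} U.~Hamenst\"adt, \emph{Signatures of surface bundles and Milnor Wood inequalities}, preprint (2012).

\bibitem[Ham20]{Ham20} U.~Hamenst\"adt, \emph{Signature of surface bundles and bounded cohomology}, preprint (2020).

\bibitem[HM79]{HM} J.~Hubbard and H.~Masur, \emph{Quadratic differentials and foliations}, Acta Math. \textbf{142} (1979), 221--274.

\bibitem[Kir97]{Kir} R.~Kirby (ed.), \emph{Problems in low-dimensional topology}, in Geometric topology (Athens, GA, 1993), Amer. Math. Soc., 1997.

\bibitem[Kot98]{Kot98} D.~Kotschick, \emph{Signatures, monopoles and mapping class groups}, Math. Res. Lett. \textbf{5} (1998), 227--234.

\bibitem[Kot04]{Kot04} D.~Kotschick, \emph{Quasi-homomorphisms and stable lengths in mapping class groups}, Proc. Amer. Math. Soc. \textbf{132} (2004), 3167--3175.

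\bibitem[KZ13]{KZ} D.~Korotkin and P.~Zograf, \emph{Tau function and the Prym class}, Contemp. Math. \textbf{593} (2013), 241--261.

\bibitem[Liu96]{Liu} K.~Liu, \emph{Geometric height inequalities}, Math. Res. Lett. \textbf{3} (1996), 693--702.

\bibitem[Mas82]{Mas} H.~Masur, \emph{Interval exchange transformations and measured foliations}, Ann. of Math. \textbf{115} (1982), 169--200.

\bibitem[Mil58]{Mil} J.~Milnor, \emph{On the existence of a connection with curvature zero}, Comment. Math. Helv. \textbf{32} (1958), 215--223.

\bibitem[Nak11]{Nak} T.~Nakanishi, \emph{Periodicities in cluster algebras and dilogarithm identities}, in Representations of algebras and related topics, Eur. Math. Soc., 2011, 407--443.

\bibitem[Str84]{Str} K.~Strebel, \emph{Quadratic differentials}, Springer, 1984.

\bibitem[Tan95]{Tan} S.-L.~Tan, \emph{The minimal number of singular fibers of a semistable curve over $\mathbf P^1$}, J. Algebraic Geom. \textbf{4} (1995), 591--596.

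\bibitem[Vee82]{Vee} W.~Veech, \emph{Gauss measures for transformations on the space of interval exchange maps}, Ann. of Math. \textbf{115} (1982), 201--242.

\bibitem[Voj88]{Voj} P.~Vojta, \emph{Diophantine inequalities and Arakelov theory}, appendix to S.~Lang, Introduction to Arakelov theory, Springer, 1988.

\bibitem[Wol83]{Wol83} S.~Wolpert, \emph{On the homology of the moduli space of stable curves}, Ann. of Math. \textbf{118} (1983), 491--523.

\bibitem[Wol90]{Wol90} S.~Wolpert, \emph{The hyperbolic metric and the geometry of the universal curve}, J. Differential Geom. \textbf{31} (1990), 417--472.

\bibitem[Woo71]{Wood} J.~Wood, \emph{Bundles with totally disconnected structure group}, Comment. Math. Helv. \textbf{46} (1971), 257--273.

\bibitem[Wu20]{Wu20} Y.~Wu, \emph{A new uniform lower bound on Weil-Petersson distance}, arXiv:2005.09196.

\bibitem[Wu26]{Wu26} Y.~Wu, \emph{The Weil-Petersson diameter of moduli space for large genus}, arXiv:2610.19707.

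\bibitem[Xia87]{Xiao} G.~Xiao, \emph{Fibered algebraic surfaces with low slope}, Math. Ann. \textbf{276} (1987), 449--466.

\end{thebibliography}

\end{document}
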